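\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\sub}[1]{\par\medskip\refstepcounter{equation}%
  \noindent\textit{(\theequation)\ #1}\ }

\newcommand{\bC}{\mathbb{C}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sp}{\mathbf{Sp}^+_L}
\newcommand{\HH}{\mathbf{H}^{++}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vac}{\mathbf{v}}
\newcommand{\bbrak}[1]{[\![#1]\!]}

\begin{document}
\title{\textbf{A Short Proof of the Structure Theorems\\
for 2D Semi-simple Field Theories}}
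\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
I give a short proof of Teleman's two theorems on semi-simple cohomological
field theories: their classification by Givental's group, and the
reconstruction of homogeneous theories from genus zero. The new step splits
every such theory into theories of rank one. It rests on a single tautological
relation, which expresses the connectedness of curves. Reconstruction follows
without Harer stability or the Mumford conjecture. The classification needs
these two results only to identify one scalar class.
\end{abstract}

\section*{Introduction}

A \emph{cohomological field theory} (CohFT), in the sense of Kontsevich and
Manin \cite{KM}, is a system of classes on the moduli spaces of stable curves
which factorise at the boundary as Gromov--Witten classes do. Its part of degree
zero amounts to a Frobenius algebra $A$. For semi-simple $A$, Teleman \cite{T}
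proved two structure theorems. All theories based on $A$ form one orbit of
Givental's group; and a homogeneous theory can be rebuilt from genus zero, as
Givental \cite{Gi} had conjectured. This paper proves both by a simpler route.
As in \cite{T}, the results concern the cohomology classes themselves, the
vacuum need not be flat, and multiplication by the Euler field may have repeated
eigenvalues.

\sub{The known proof.}
Teleman starts by classifying two auxiliary kinds of theories on smooth
surfaces, with parametrised and with free boundaries. This depends on the stable
cohomology of mapping class groups, determined by Harer, Looijenga, Madsen and
Weiss \cite{H,Lo,MW}. He then extends these theories to nodal curves and shows
that the extension is unique. To obtain reconstruction, he varies the theory
over its Frobenius manifold and derives differential equations for the
classifying data. The later accounts known to me, Chiarello's exposition \cite{C}
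and the version for F-CohFTs by Borot, Ragni and Rossi \cite{BRR}, follow the
same plan. The resulting dependence of the applications on surface topology is
pointed out in \cite{PPZ,GJ}.

\sub{What changes here.}
I show directly that one element of Givental's group turns any semi-simple CohFT
into a direct sum of theories of rank one. Reconstruction then follows from a
first-order computation at a single point. Its proof uses no stability theorem,
no patching over strata and no differential equations on a Frobenius manifold.

The classification is reduced to a question about one additive, scalar-valued
class. To answer it, I still need the stable cohomology and the scalar case of
Teleman's Euler class argument, which is proved in full below. The auxiliary
theories of \cite{T} are not needed for either theorem, and I do not discuss
them.

\sub{Relation to earlier work.}
The group action is due to Givental. Section~\ref{action} follows the treatment
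of Pandharipande, Pixton and Zvonkine \cite[\S2]{PPZ}, with proofs included. The
conclusion of the genus zero step, Proposition~\ref{zero}, is known from the
theory of Dubrovin and Givental \cite{Du,Gi}. The rank one classification was
conjectured by Manin and Zograf \cite{MZ}, and the two lemmas of
Section~\ref{rankone} adapt the arguments of \cite[\S3, \S5]{T}.

Tautological relations have been used to reconstruct \emph{potentials} in genus
one \cite{DZ}, in genus two \cite{Li,Le}, and for $r$-spin theory \cite{FSZ}.
The relation used here, Lemma~\ref{relation}, is an easy cohomological relative
of the modified diagonal relation of Gross and Schoen \cite{GS} and of the
nilpotence theorem of Voevodsky and Voisin \cite{Ve,Vo}. Its use was suggested
by the contractibility of the Ran space of a connected curve \cite{BD}. As far
as I know, the application to field theories, Proposition~\ref{higher}, is new.

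\section{Definitions and statement of results}\label{summary}

\sub{Notation.}
Cohomology has complex coefficients; any algebraically closed field of
characteristic zero would serve as well. A class has \emph{degree $k$} if it
lies in $H^{2k}$, and the operator $\deg$ multiplies it by $k$. The map
$\pi:\Mb_{g,n+1}\to\Mb_{g,n}$ forgets the last point, and has disjoint sections
$s_1,\dots,s_n$. The pull-back $\pi^*$ is injective. Put
$\kappa_j=\pi_*\psi_{n+1}^{j+1}$, so that $\kappa_0=2g-2+n$ and $\kappa_{-1}=0$.
The $\kappa_j$ are additive under gluing maps, and for $j\ge1$
\begin{equation}\label{compare}
\kappa_j=\pi^*\kappa_j+\psi_{n+1}^j,\qquad
\psi_i^j=\pi^*\psi_i^j+s_{i*}\psi_i^{j-1},\qquad s_i^*\psi_{n+1}=0 .
\end{equation}
Both $\psi_i^k$ and $\kappa_k$ have integral $1$ over $\Mb_{0,k+3}$. For a
series $a=\sum_{j\ge-1}a_jz^j$, write $\kappa[a]=\sum a_j\kappa_j$.

Throughout, $A$ is a semi-simple Frobenius algebra, with unit $\one$, trace
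$\theta$ and pairing $\beta(v,w)=\theta(vw)$. Its projectors $P_i$ form an
orthogonal basis, and $b^{(i)}$ denotes the coefficient of $P_i$ in $b$. Put
$\theta_i=\theta(P_i)$ and $\alpha=\sum\theta_i^{-1}P_i$. We use $\beta$ to form
adjoints and to identify $A\otimes A$ with $\End(A)$; thus
$\Id=\sum\theta_i^{-1}P_i\otimes P_i$.

\sub{Field theories.}
A \emph{collection} is a system of $\mathfrak S_n$-equivariant linear maps
$\Omega_{g,n}:A^{\otimes n}\to H^{ev}(\Mb_{g,n})$, for $2g-2+n>0$. (For odd
classes, see Remark~\ref{odd}.) It is a \emph{CohFT based on $A$} if
$\Omega_{0,3}(u,v,w)=\theta(uvw)$ and two axioms hold.
\begin{itemize}
\item \emph{Gluing.} The pull-back of $\Omega$ by a gluing map, separating or
not, is the product of the $\Omega$'s on the factors, with $\Id\in A\otimes A$
inserted at the node.
\item \emph{Vacuum.} There is a series $\vac=\sum\vac_kz^k\in A\bbrak z$ with
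\[
\Omega_{g,n+1}(v_1,\dots,v_n,\vac(\psi_{n+1}))=\pi^*\Omega_{g,n}(v_1,\dots,v_n).
\]
\end{itemize}
By gluing, the part of degree zero of a CohFT is the \emph{trivial theory}
$I_A(v_1,\dots,v_n)=\theta(\alpha^gv_1\cdots v_n)$. It follows that
$\vac_0=\one$. The vacuum is \emph{flat} if $\vac=\one$. In general it is unique
and computable in genus zero, since integrating the axiom gives, for $k\ge1$,
\begin{equation}\label{vaczero}
\beta(w,\vac_k)=-\sum_{j<k}\int_{\Mb_{0,k+3}}
\psi_{k+3}^j\,\Omega_{0,k+3}(w,\one,\dots,\one,\vac_j).
\end{equation}

\sub{Givental's group.}
A series $E\in\End(A)\bbrak z$ is \emph{symplectic} if $E(z)E(-z)^*=\Id$. Those
with $E(0)=\Id$ form the group $\Sp$. For any symplectic $E$, set
\begin{equation}\label{weights}
S=E^{-1},\qquad W_E(z,w)=\frac{\Id-S(z)S(w)^*}{z+w}.
\end{equation}
Given a collection $\Omega$, define $E\star\Omega$ as the following sum over
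stable graphs $\Gamma$. Place $\Omega$ at each vertex, $S(\psi)$ on each leg and
$W_E(\psi',\psi'')$ on each edge. Contract the tensors, push forward by the
gluing map of $\Gamma$, and divide by $|\mathrm{Aut}\,\Gamma|$.

For $b\in A\bbrak z$, define
\[
(\tau_b\Omega)_{g,n}(v_1,\dots,v_n)=
\pi_*\Omega_{g,n+1}(v_1,\dots,v_n,b(\psi_{n+1})).
\]
If $\zeta$ lies in $\HH=z^2A\bbrak z$, then $\tau_\zeta$ raises degrees, and the
\emph{translation} $T_\zeta=\exp(-\tau_\zeta)$ is defined. Together these
operations form the action of $\Sp\ltimes\HH$ described in \cite[\S6]{T} and
\cite[\S2]{PPZ}, with the signs of the former. The orbit of $I_A$ is the set of
all $E\star T_\zeta I_A$, and we only use it in this explicit form. If $T_z$
denotes translation by $z\one$ in the affine group of $A\bbrak z$, then
$T_zET_z^{-1}=ET_\zeta$ with $\zeta=z(E^{-1}\one-\one)\in\HH$.

\sub{Reconstruction from genus zero.}
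An Euler field of weight $d$ is specified by its value $\xi\in A$ at the base
point and by its grading operator $\mu=-\mu^*\in\End(A)$. A CohFT is
\emph{homogeneous} for this field if\footnote{In \cite[\S7]{T}, homogeneity is
imposed along the whole Frobenius manifold. Equation \eqref{homog} is that
condition at the base point, with the sign conventions of \cite[\S1.2]{PPZ}.}
\begin{equation}\label{homog}
\Big(\deg+\tau_\xi-\frac d2\,\kappa_0\Big)\Omega\,(v_1,\dots,v_n)
=\sum_i\Omega(v_1,\dots,\mu v_i,\dots,v_n).
\end{equation}
Gromov--Witten theories are homogeneous and have flat vacuum. For them, the
following is Givental's conjecture.

\begin{thmone}[Teleman]
Let $\Omega$ be a homogeneous CohFT based on $A$, with vacuum $\vac$. The
recursion
\begin{equation}\label{recursion}
[E_{k+1},(\xi\cdot)]=(\mu+k)E_k,\qquad E_0=\Id,
\end{equation}
has a unique solution $E=\sum E_kz^k$. This lies in $\Sp$, and
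\[
\Omega=E\star T_\zeta I_A,\qquad \zeta=z(E^{-1}\vac-\one).
\]
In view of \eqref{vaczero}, $\Omega$ is thus explicitly determined by genus zero
data. If the vacuum is flat, the Frobenius algebra and the Euler field are
enough.
\end{thmone}

\sub{The classification.}
Without homogeneity, every group element occurs.

\begin{thmtwo}[Teleman]
The CohFTs based on $A$ are exactly the collections $E\star T_\zeta I_A$, with
$E\in\Sp$ and $\zeta\in\HH$. The theory determines the pair $(E,\zeta)$, and its
vacuum is $E(\one+\zeta/z)$. In particular, the theories with flat vacuum make
up the orbit of $I_A$ under $T_z\,\Sp\,T_z^{-1}$.
\end{thmtwo}

\sub{Plan of the proof.}
Call a list of projectors \emph{mixed} if its entries are not all equal. A
collection is \emph{diagonal} if it vanishes on all mixed lists. Both theorems
will be deduced from the next one.

\begin{theorem}[Splitting]\label{split}
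Every CohFT based on $A$ has the form $E\star\Phi$, with $E\in\Sp$ and $\Phi$ a
diagonal CohFT.
\end{theorem}

In genus zero, this is linear algebra. For higher genus, think of the projectors
as colours. Once genus zero is diagonal, two points of the same colour merge
when they collide, while a collision of different colours gives zero. Take a
class with a red point and a blue point, and add a second red point. Moving it
to the red point returns the original class, and moving it to the blue point
gives zero. On one connected curve, these two positions are homologous. In a
family, their difference is only nilpotent, but that is enough, because the
operation can be repeated.

Section~\ref{action} collects the formal properties of the action, and
Section~\ref{splitting} proves Theorem~\ref{split}. Sections~\ref{rankone}
and~\ref{reconstruction} deduce Theorems~2 and~1. They are independent of each
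other.

\section{The group action}\label{action}

The graph sum makes sense for all symplectic series, including those with
coefficients in $\bC[\epsilon]/\epsilon^2$. The first two lemmas allow such
coefficients.

\begin{lemma}\label{group}
We have $E\star(F\star\Omega)=(EF)\star\Omega$. If $\Omega$ satisfies the gluing
axiom, so does $E\star\Omega$.
\end{lemma}

\begin{proof}
Substituting one graph sum into the other gives graphs with two kinds of edges.
Their weights add up to $W_F+F(z)^{-1}W_E\,(F(w)^{-1})^*=W_{EF}$, and the legs
carry $F^{-1}E^{-1}$. This is the first claim.

By the excess intersection formula for boundary strata \cite[Appendix]{GP}, the
pull-back of $E\star\Omega$ by a gluing map is a sum over graphs with a
distinguished edge. If this edge arises by degenerating a vertex, it carries
$\Id$, by the gluing axiom for $\Omega$. If it was already present, it carries
$W_E$ times the normal Euler class $-(\psi'+\psi'')$. The total is
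$S(\psi')S(\psi'')^*$, the weight of two legs contracted with $\Id$.
\end{proof}

\begin{lemma}\label{leading}
Let $\Omega$ be a CohFT and let $E=\Id+rz^k+O(z^{k+1})$ be symplectic. If $k=0$,
assume that $r$ is a multiple of $\epsilon$. Then $E\star\Omega-\Omega$ vanishes
below degree $k$, and for $i\ne j$
\[
\int_{\Mb_{0,k+3}}(E\star\Omega-\Omega)(P_j,P_i,\dots,P_i)=-\beta(rP_j,P_i).
\]
\end{lemma}

\begin{proof}
Each edge, and each leg modified by $S-\Id$, raises the degree by at least $k$.
So the terms contributing to the integral have $I_A$ at the vertices, and either
one edge or one modified leg. A vertex receiving an unmodified $P_j$ and an
unmodified $P_i$ gives zero. By stability, there is such a vertex unless the
first leg is the modified one. That term is $-\beta(rP_j,P_i)\psi_1^k$.
\end{proof}

\begin{lemma}\label{extra}
Let $\Phi$ be a CohFT with vacuum $\vac$, and let $E=S^{-1}\in\Sp$.
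\begin{enumerate}
\item[(i)] $E\star\Phi$ is a CohFT based on $A$, with vacuum $E\vac$.
\item[(ii)] Let $b\in A\bbrak z$, and let $U$ be multiplication by $b(0)$. Then
$\tau_b(E\star\Phi)$ is the first variation of $E\star\Phi$ under
$\delta\Phi=\tau_{Sb}\Phi$ and $\delta S=[U,S]/z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the graph sum for $(E\star\Phi)_{g,n+1}(\dots,b(\psi_{n+1}))$. Each
graph in it comes from a stable graph of type $(g,n)$. The new leg is attached
either to an old vertex, or to a trivalent vertex of genus zero inserted in a
leg or an edge. Call these \emph{vertex terms} and \emph{inserted terms}.

In a vertex term, use \eqref{compare} to rewrite the weight of each old
half-edge at that vertex:
\[
f(\psi_i)=\pi^*f(\psi_i)+s_{i*}\frac{f(\psi_i)-f(0)}{\psi_i}.
\]
The sections are disjoint, so at most one correction occurs at a time. Along
$s_i$ we have $\psi_{n+1}=0$, and by gluing the new input acts on the $i$th one
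as $U$. Each correction therefore has the shape of an inserted term. With these
included, and $W=W_E$, the total weights of an insertion in a leg and in an edge
are
\begin{align*}
&U\,\frac{S(z)-\Id}{z}+W(z,0)\,U=\frac{[U,S(z)]}{z}=\delta S,\\
&U\,\frac{W(z,w)-W(0,w)}{z}+\frac{W(z,w)-W(z,0)}{w}\,U+W(z,0)\,U\,W(0,w)
=:\delta W .
\end{align*}
Substituting \eqref{weights} gives
$(z+w)\,\delta W=-\delta S(z)S(w)^*-S(z)\,\delta S(w)^*$. Hence $\delta S$
preserves the symplectic condition to first order, and $\delta W$ is the
variation of $W$ that it induces.

Now apply $\pi_*$. What is left of the vertex terms puts $\tau_{Sb}\Phi$ at one
vertex. The insertions put $\delta S$ on one leg or $\delta W$ on one edge. This
proves (ii).

For (i), take $b=E\vac$ and do not push forward. Then $U=\Id$, so the insertions
have weight zero. What is left of the vertex terms has $\pi^*\Phi$ at one
vertex, and these terms add up to $\pi^*(E\star\Phi)$. Gluing holds by
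Lemma~\ref{group}, and $\Phi_{0,3}$ is unchanged.
\end{proof}

\sub{Translates of the trivial theory.}\label{kappa}
For $a\in zA\bbrak z$, define
\[
K_a(v_1,\dots,v_n)=\theta\big(\alpha^ge^{\kappa[a]}v_1\cdots v_n\big).
\]
Additivity of the $\kappa_j$ and \eqref{compare} show that $K_a$ is a CohFT with
vacuum $e^{-a}$, and that
\begin{equation}\label{push}
\pi_*\big(e^{\kappa[a]}\,b(\psi_{n+1})\big)=e^{\kappa[a]}\,\kappa[e^ab/z].
\end{equation}
Given $\zeta\in\HH$, let $e^{-a}=\one+t\zeta/z$. Then $da/dt=-e^a\zeta/z$, so
$dK_a/dt=-\tau_\zeta K_a$ by \eqref{push}. At $t=1$ we obtain
\begin{equation}\label{translate}
T_\zeta I_A=K_a,\qquad\text{where }e^{-a}=\one+\zeta/z .
\end{equation}
This matches the $\zeta\in\HH$ bijectively with the $a\in zA\bbrak z$. By
Lemma~\ref{extra}(i), every $E\star T_\zeta I_A$ is a CohFT with vacuum
$E(\one+\zeta/z)$.

\section{Semi-simple theories: splitting}\label{splitting}

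For a set $J$ of markings, $D_J$ denotes the boundary divisor on which exactly
the points of $J$ lie on a tail of genus zero. We write $v_J$ for the
corresponding part of a list $v$ of inputs. If $v$ is mixed, then every term in
the gluing formula for $\Omega(v)$ has a factor whose inputs are mixed.

\sub{Genus zero.}
We use two results of Keel \cite{K}. For distinct markings $p,q,r,s$, the sum of
the divisors in $\Mb_{0,n}$ separating $\{p,q\}$ from $\{r,s\}$ is cohomologous
to the sum of those separating $\{p,r\}$ from $\{q,s\}$. Moreover, the $D_J$
generate $H^\bullet(\Mb_{0,n})$ as a ring. By Poincar\'e duality, a class below
the top degree is therefore zero if it vanishes on every $D_J$.

\begin{proposition}\label{zero}
For every CohFT $\Omega$, there is an $F\in\Sp$ such that $F\star\Omega$ is
diagonal in genus zero.
\end{proposition}

\begin{proof}
Suppose that the mixed values of $\Omega$ in genus zero vanish below degree $k$.
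This holds for $k=1$. For mixed $v$, let $x(v)$ be the part of degree $k$ of
$\Omega_{0,n}(v)$. In the gluing formula, a mixed factor takes up the whole
degree $k$, so
\begin{equation}\label{leibniz}
x(v)|_{D_J}=x\big(v_J,\textstyle\prod v_{J^c}\big)\otimes1
+1\otimes x\big(v_{J^c},\textstyle\prod v_J\big).
\end{equation}
Here each product of projectors is either zero, or completes a mixed list.

Put $f(v)=\int x(v)$ for mixed lists of length $k+3$. On $\Mb_{0,k+4}$,
integrate $x(P_i,P_i,P_j,P_l,\dots)$, with $j,l\ne i$, against Keel's relation
for the first four points. A term of \eqref{leibniz} contributes only when its
factor $1$ lives on $\Mb_{0,3}$. The result is
\[
f(P_i,P_j,P_l,\dots)+\delta_{jl}\,f(P_i,P_i,P_j,\dots)=0 .
\]
Thus $f$ vanishes on lists with three different projectors. On mixed lists of
$P_i$'s and $P_j$'s, it changes sign when one $P_i$ is replaced by $P_j$. So $f$
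is determined by the numbers $f_{ij}=f(P_j,P_i,\dots,P_i)$, and
$f_{ji}=(-1)^{k+1}f_{ij}$.

Define $r_k\in\End(A)$ by $\beta(r_kP_j,P_i)=f_{ij}$ for $i\ne j$, with zeros on
the diagonal. Then $r_k^*=(-1)^{k+1}r_k$, so $\exp(r_kz^k)\in\Sp$. Replace
$\Omega$ by $\exp(r_kz^k)\star\Omega$. By Lemma~\ref{leading}, this changes
nothing below degree $k$ and makes all $f_{ij}$ zero. Now $f=0$, so $x=0$ for
$n\le k+3$. For larger $n$, the class $x$ lies below the top degree, and it
vanishes by \eqref{leibniz} and induction on $n$.

We have passed from $k$ to $k+1$. The product
$F=\cdots\exp(r_2z^2)\exp(r_1z)$ converges $z$-adically and has the required
property.
\end{proof}

\sub{A tautological relation.}
Let $g\ge1$. For markings $p\ne t$, put $\Delta_{pt}=\sum_{J\ni p,t}D_J$. This
is the locus where $p$ and $t$ collide, and it is compatible with pull-back by
the maps forgetting other points.

We need one standard fact of Hodge theory \cite[Cor.~8.2.8]{De}. If
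$\iota:Y\to X$ is a morphism of smooth projective varieties, with $Y$ possibly
disconnected, then every class on $X$ which vanishes on $X\setminus\iota(Y)$ is
in the image of $\iota_*$. This extends to our orbifolds by passing to smooth,
generically finite covers.

\begin{lemma}\label{relation}
Let $g\ge1$, $n\ge2$ and $m\ge6g$. On $\Mb_{g,n+m}$, the class
\[
R=\prod_{t=n+1}^{n+m}(\Delta_{1t}-\Delta_{2t})
\]
is a sum of push-forwards by gluing maps whose factors all have genus less
than $g$.
\end{lemma}

\begin{proof}
The complement of the images of these gluing maps is the space $M^{rt}_{g,n+m}$
of curves with a smooth component of genus $g$. It suffices to show that $R$
vanishes there.

Let $C\to B=M^{rt}_{g,2}$ be the family of genus $g$ components, with the two
sections $p_1,p_2$ given by the markings. Contracting the rational tails defines
a map from $M^{rt}_{g,n+m}$ to the fibre power $C^m$ over $B$. Under this map,
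$\Delta_{1t}-\Delta_{2t}$ is the pull-back of $[p_1]-[p_2]$ from the factor
indexed by $t$. Since the curves are connected, this class vanishes on the
fibres of $C^m\to B$. It therefore lies in the first step of the Leray
filtration. That filtration is multiplicative, and its $m$th step is zero,
because $m>6g-2=\dim_{\mathbb R}B$.
\end{proof}

\begin{proposition}\label{higher}
A CohFT $\Phi$ which is diagonal in genus zero is diagonal in every genus.
\end{proposition}

\begin{proof}
Suppose not. Let $g\ge1$ be the smallest genus with a non-zero mixed value. Let
$k$ be the lowest degree occurring in the mixed values of genus $g$, for any
number of points. For mixed $v$, write $x(v)$ for the part of degree $k$ of
$\Phi_g(v)$. The gluing axiom gives two facts.
\begin{enumerate}
\item[(a)] $x(v)$ pulls back to zero under the gluing maps whose factors all
have genus less than $g$.
\item[(b)] On $D_J$, the class $x(v)$ is zero if $v_J$ is mixed, and equals
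$x(v_{J^c},P_i)\otimes1$ if all entries of $v_J$ are $P_i$.
\end{enumerate}
In the last case, the factor of genus $g$ is mixed and takes up the whole degree
$k$.

Fix a mixed list $v$ of length $n$, ordered so that $v_1\ne v_2$. Let
$x_m=x(v,v_1,\dots,v_1)$, with $m$ extra copies of $v_1$. For $m\ge1$ and
$t=n+m$, I claim that
\begin{equation}\label{step}
\pi_*\big((\Delta_{1t}-\Delta_{2t})\,x_m\big)=x_{m-1}.
\end{equation}
Indeed, $\Delta_{2t}\,x_m=0$ by (b). In $\Delta_{1t}$, the section $D_{\{1,t\}}$
contributes $x_{m-1}$. On each other $D_J$ in $\Delta_{1t}$, the map $\pi$
forgets a point on the factor of genus zero. By (b), $x_m$ is pulled back from
the other factor, so its push-forward is zero. This proves \eqref{step}.

By \eqref{step} and the projection formula, forgetting all $m$ extra points
pushes $R\,x_m$ forward to $x_0=x(v)$. For $m\ge6g$, Lemma~\ref{relation} and
(a) give $R\,x_m=0$. So $x(v)=0$ for every mixed $v$, a contradiction.
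\end{proof}

Propositions~\ref{zero} and~\ref{higher} prove Theorem~\ref{split}, with
$E=F^{-1}$.

\begin{remark}\label{odd}
Nothing was lost by excluding odd cohomology. If it is allowed, let $x$ be the
component of a CohFT in the lowest odd cohomology group that occurs. It vanishes
in genus zero. Facts (a) and (b) would hold in the first genus where $x$ has a
non-zero mixed value, so $x$ is diagonal. Now glue two copies of $\Mb_{g,n}$,
with $n\ge2$ and all inputs $P_i$. The two orderings of the factors give
opposite signs to the term $x\otimes x$ in the gluing axiom. Hence $x=0$ for
$n\ge2$, and then for all $n$ by the vacuum axiom.
\end{remark}

\sub{Diagonal theories.}\label{diagonal}
A \emph{primitive class} will mean a system of $\mathfrak S_n$-invariant classes
$x_{g,n}\in H^{ev}(\Mb_{g,n})$, for $n\ge1$, which have no constant term, are
additive under gluing maps, and satisfy $x_{g,n+1}=\pi^*x_{g,n}$. A primitive
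class vanishes in genus zero, because $\Mb_{0,3}$ is a point.

Let $\Phi$ be a diagonal CohFT, and write its vacuum as $e^{-a}$, with
$a\in zA\bbrak z$. Taking logarithms, define classes $x^{(i)}$ by
\begin{equation}\label{normal}
\Phi_{g,n}(P_i,\dots,P_i)=\theta_i^{1-g}
\exp\big(\kappa[a^{(i)}]+x^{(i)}_{g,n}\big),\qquad n\ge1 .
\end{equation}
The gluing axiom makes $x^{(i)}$ additive. By \eqref{compare}, the vacuum axiom
makes it compatible with $\pi^*$. So each $x^{(i)}$ is primitive. The series $a$
and the classes $x^{(i)}$ determine $\Phi$, including $\Phi_{g,0}$, since
$\pi^*$ is injective. In particular, $\Phi=K_a$ if all $x^{(i)}$ vanish.

Finally, if $h\in A\bbrak z$ is odd in $z$, then multiplication by $e^h$ belongs
to $\Sp$. Like any symplectic series of diagonal matrices, it preserves diagonal
collections, because stable graphs are connected.

\section{Rank one theories and the classification}\label{rankone}

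It remains to find the primitive classes. This is the only section which uses
the topology of mapping class groups, through the following statement.

\begin{theorem}[Harer, Looijenga, Madsen--Weiss \cite{H,Lo,MW}]\label{stable}
Fix $k$. For all large $G$ and all $n$, the map
$\bC[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]\to H^\bullet(M_{G,n})$ is an
isomorphism up to $H^{2k}$.
\end{theorem}

We also use the Gysin sequence. If $j:Y\hookrightarrow X$ is a closed complex
sub-orbifold and a class $x$ vanishes on $X\setminus Y$, then $x=j_*y$ for some
$y$, and $x|_Y$ is $y$ times the normal Euler class.

\begin{lemma}\label{smooth}
Let $x$ be a primitive class of degree $k$. There is a constant $c$, equal to
zero if $k$ is even, such that $x=c(\kappa_k-\psi_1^k)$ on $M_{G,1}$ for all
large $G$.
\end{lemma}

\begin{proof}
On $M_{G,1}$, write $x$ as a polynomial $f_G(\kappa_j;\psi_1)$. For large $G$
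and $H$, the class $x-f_{G+H}$ on $\Mb_{G+H,1}$ vanishes on the smooth locus.
Its restriction to the divisor $M_{G,2}\times M_{H,1}$ is thus a multiple of
$\psi'+\psi''$. By Theorem~\ref{stable}, we may substitute $\psi'=t$ and
$\psi''=-t$. Using \eqref{compare}, we get the polynomial identity
\[
f_{G+H}(\kappa_j'+\kappa_j'';\psi_1)
=f_G(\kappa_j'-t^j;\psi_1)+f_H(\kappa_j'';-t).
\]
Setting $t=\kappa_j''=0$ gives $f_{G+H}=f_G$, and likewise $f_{G+H}=f_H$.
Setting only $t=0$ then shows that this polynomial has the form
$c\kappa_k+c'\psi_1^k$. On $M_{G,2}$ we have
$x=c\kappa_k-c\psi_2^k+c'\psi_1^k$, so $c'=-c$ by symmetry. The identity now
reduces to $c\,(t^k+(-t)^k)=0$.
\end{proof}

\begin{lemma}\label{boundary}
If $c=0$, then $x=0$.
\end{lemma}

\begin{proof}
By pull-back, $x$ vanishes on $M_{G,n}$ for all large $G$ and all $n\ge1$. We
argue by induction on the genus. Suppose that $x$ vanishes in genus less than
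$g$, where $g\ge1$. It suffices to show that $x_{g,1}=0$.

Fix a large $G$. Let $V\subset\Mb_{G+g,1}$ be the open set of curves whose
marked component has geometric genus at least $G$. Normalise such a curve at all
nodes lying on that component, and divide $V$ into finitely many pieces by the
combinatorial type of the result. Each piece $Y$ is the quotient by a finite
group of a product
\[
\tilde Y=M_{\gamma,\nu}\times\textstyle\prod_l\Mb_{g_l,n_l},\qquad\gamma\ge G .
\]
Locally, $Y$ is cut out by the smoothing parameters of the chosen nodes. Its
normal Euler class is the product of their factors $-(\psi'+\psi'')$.

Smoothing any of these nodes increases $3\gamma+\nu$. List the pieces by
decreasing $3\gamma+\nu$. Then the union of each initial segment of the list is
open, and contains its last piece as a closed sub-orbifold. The list starts with
$M_{G+g,1}$ and ends with $Z=M_{G,2}\times\Mb_{g,1}$. On every piece other than
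$Z$, all the $g_l$ are less than $g$, so $x$ restricts to zero by additivity.

Up to degree $k$, Theorem~\ref{stable} identifies $H^\bullet(\tilde Y)$ with a
polynomial ring over $H^\bullet(\prod\Mb_{g_l,n_l})$, in the $\kappa$- and
$\psi$-classes of $M_{\gamma,\nu}$. Each factor $\psi'+\psi''$ is monic and
linear in one of these variables. So multiplication by the Euler class is
injective in this range. By the Gysin sequence, the vanishing of $x$ extends
across one piece after another, and $x=0$ on $V\setminus Z$.

Hence $x|_Z=1\otimes x_{g,1}$ is a multiple of $\psi'+\psi''$. It does not
involve the variable $\psi'$ from $M_{G,2}$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem 2]
First take $A=\bC$ with $\theta(1)=1$, and an odd series $h$. The theory
$e^h\star K_h$ has flat vacuum by Lemma~\ref{extra}(i). By \eqref{normal}, it
equals $\exp y(h)$ for a primitive class $y(h)$. On $M_{G,1}$ only the graph
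without edges contributes, so there $y(h)=\kappa[h]-h(\psi_1)$. Given any
primitive class $x$, Lemma~\ref{smooth} provides an odd $h$ such that $x-y(h)$
has $c=0$ in every degree. Then $x=y(h)$ by Lemma~\ref{boundary}.

Now let $\Omega$ be any CohFT based on $A$. Write $\Omega=E\star\Phi$, with
$\Phi$ diagonal as in \eqref{normal}. Choose an odd $h\in A\bbrak z$ with
$x^{(i)}=y(h^{(i)})$ for all $i$. The theory $e^h\star K_{a+h}$ is diagonal and
has vacuum $e^{-a}$. On the inputs $(P_i,\dots,P_i)$, the factor
$\theta_i^{1-g}\exp\kappa[a^{(i)}]$ comes out of its graph sum by the projection
formula, and leaves $\exp y(h^{(i)})$. So this theory is $\Phi$, and
\[
\Omega=(Ee^h)\star K_{a+h}.
\]
By \eqref{translate}, $\Omega$ lies in the orbit of $I_A$. The converse and the
formula for the vacuum were proved in \S\ref{kappa}.

For uniqueness, restrict $E\star K_a$ to $M_{G,2}$ and use Theorem~\ref{stable}
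to set $\psi_2$ and the $\kappa_j$, $j>0$, to zero. What remains is
$\beta(E^{-1}(\psi_1)v_1,\alpha^Gv_2)$. As $G\to\infty$, this determines $E$.
The vacuum then determines $\zeta$.
\end{proof}

\section{Homogeneous theories: reconstruction}\label{reconstruction}

We now prove Theorem~1, without using Section~\ref{rankone}. Let $\Omega$ be
homogeneous. By Theorem~\ref{split}, write $\Omega=E\star\Phi$ with $\Phi$
diagonal. Put $S=E^{-1}$ and $U=(\xi\cdot)$. Primes denote $z$-derivatives.

\sub{Homogeneity as a first variation.}
Each term of \eqref{homog} is a first variation of the graph sum $E\star\Phi$.
\begin{itemize}
\item The operator $\deg$ acts by $\deg$ at the vertices, by $z\partial_z$ on
the legs, and by $z\partial_z+w\partial_w+1$ on the edges. The last is the
variation of $W_E$ induced by $\delta S=zS'$.
\item The operator $\tau_\xi$ is described by Lemma~\ref{extra}(ii).
\item The number $\kappa_0$ is a sum over the vertices.
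\item The right-hand side is the variation $\delta S=S\mu$. This leaves $W_E$
unchanged, because $\mu^*=-\mu$.
\end{itemize}
So \eqref{homog} says that $E\star\Phi$ is stationary under
\[
\delta\Phi=\Big(\deg+\tau_{S\xi}-\frac d2\,\kappa_0\Big)\Phi,\qquad
\delta S=zS'+\frac{[U,S]}z-S\mu .
\]
The corresponding variation of $E$ is $E\sigma$, where
\begin{equation}\label{sigma}
\sigma=E^{-1}\Big(zE'+\mu E+\frac{[U,E]}z\Big)\in\End(A)\bbrak z .
\end{equation}
All these variations preserve the symplectic condition, so
$\sigma(z)+\sigma(-z)^*=0$. Write
$(\Id+\epsilon\sigma)\star\Phi=\Phi+\epsilon\,\hat\sigma(\Phi)$; the collection
$\hat\sigma(\Phi)$ is linear in $\sigma$. Cancelling $E$ by Lemma~\ref{group},
we find
\begin{equation}\label{stationary}
\hat\sigma(\Phi)+\delta\Phi=0 .
\end{equation}

\sub{The recursion for $E$.}
Split $\sigma$ into its diagonal and off-diagonal parts in the basis $P_i$. Both
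are infinitesimally symplectic. The collection $\delta\Phi$ is diagonal, and so
is the contribution of the diagonal part of $\sigma$ to \eqref{stationary}. The
contribution of the off-diagonal part must therefore vanish on mixed lists. If
that part had a leading term $rz^k$, Lemma~\ref{leading} would give
$\beta(rP_j,P_i)=0$ for all $i\ne j$, that is, $r=0$. So $\sigma$ is diagonal.
It is then self-adjoint, and hence odd in $z$.

Choose the odd series $h\in A\bbrak z$ with $zh'=-\sigma$. Replace the pair
$(E,\Phi)$ by $(Ee^h,e^{-h}\star\Phi)$. The new $\Phi$ is still diagonal. Since
$e^h$ commutes with $U$ and $\sigma$, formula \eqref{sigma} shows that $\sigma$
becomes $\sigma+zh'=0$. The equation $\sigma=0$ is precisely the recursion
\eqref{recursion}, which thus has a solution in $\Sp$.

To see that there is no other solution, decompose all matrices into blocks along
the eigenspaces of $U$. The equation $\mu=[E_1,U]$ shows that the diagonal
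blocks of $\mu$ vanish. Given $E_k$, the recursion determines the off-diagonal
blocks of $E_{k+1}$. The next equation says that $(\mu+k+1)E_{k+1}$ has zero
diagonal blocks. This expresses the diagonal blocks of $E_{k+1}$ in terms of the
off-diagonal ones.

\sub{Vanishing of the primitive classes.}
With $\sigma=0$, equation \eqref{stationary} reads $\delta\Phi=0$. Write $\Phi$
as in \eqref{normal}, evaluate on $(P_i,\dots,P_i)$, and divide by the
invertible class $\Phi(P_i,\dots,P_i)$. As $x^{(i)}$ is compatible with $\pi^*$,
formula \eqref{push} gives
\[
\deg x^{(i)}+\kappa[c^{(i)}]=0,\qquad
c=za'+\frac{e^a\cdot S\xi}{z}-\frac d2\,\one .
\]
The series $c$ does not depend on $(g,n)$. On $\Mb_{0,j+3}$ we have $x^{(i)}=0$
and $\kappa_j\ne0$, so the coefficient of $z^j$ in $c$ vanishes for every
$j\ge0$. Hence $\kappa[c]=0$ and $\deg x^{(i)}=0$ in all genera. Since $x^{(i)}$
has no constant term, it is zero.

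We conclude that $\Phi=K_a$. By Lemma~\ref{extra}(i), the vacuum of $\Omega$ is
$\vac=Ee^{-a}$. Formula \eqref{translate} now gives $\Omega=E\star T_\zeta I_A$
with $\zeta=z(E^{-1}\vac-\one)$, and Theorem~1 is proved. \qed

\end{document}
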